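\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mfg}{\mathfrak g}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dif}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[The Coulomb phase of lattice Yang--Mills]{The Coulomb phase of non-abelian lattice Yang--Mills in dimension five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that lattice Yang--Mills theory with the Wilson action has no mass gap at weak coupling in dimension $d\ge5$, for every compact connected semisimple structure group, including $SU(N)$. At each fixed weak coupling, the block averaged curvature in the infinite volume periodic states converges at large distances to $\dim G$ independent free Maxwell fields. The proof is a self-contained renormalisation group argument, in which one convexity inequality controls the large fields at all scales.
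\end{abstract}

\maketitle

\section{Introduction}

Let $G\subset U(N)$ be a compact connected Lie group whose Lie algebra $\mfg\ne0$ is semisimple, for instance $SU(N)$ with $N\ge2$ or $SO(N)$ with $N\ge3$. In this paper we identify the long distance behaviour of weakly coupled lattice Yang--Mills theory with gauge group $G$ in dimension $d\ge5$. The theory is massless, and it scales to a free field.

We first describe the model. A configuration on the torus $(\Z/n\Z)^d$ assigns $U_e\in G$ to each oriented edge, with $U_{e^{-1}}=U_e^{-1}$. A plaquette $p$ is specified by its lowest corner $x_p$ and two directions, and $U_p$ is the holonomy around $p$ starting from $x_p$. With the normalisation of \cite{Cha,SSZ}, the Wilson measure is
\begin{equation}\label{measure}
\dif\mu_n(U)\propto\exp\Big(N\beta\sum_p\mathrm{Re}\,\Tr\,U_p\Big)\dif U
\propto\exp\Big(-\frac1{2g^2}\sum_p|U_p-I|^2\Big)\dif U,\qquad g=(N\beta)^{-1/2},
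\end{equation}
where $\dif U$ is the product Haar measure and $|\cdot|$ is the Hilbert--Schmidt norm. A \emph{periodic state} is a weak limit point $\mu$ of $\mu_{2^k}$ as $k\to\infty$. It is invariant under all symmetries of $\Z^d$.

Let $\tau_a$ be the translation by $a$ in the first direction. We say that $\mu$ has a \emph{mass gap} if there are $m,C>0$ such that
\begin{equation}\label{gap}
\big|\E[f\,\tau_ah]-\E[f\,\tau_bh]\big|\le Ce^{-ma}\|f\|_\infty\|h\|_\infty\qquad(0\le a\le b)
\end{equation}
for all bounded local gauge invariant functions $f$ of the edges in $\{x_1\le0\}$ and $h$ of the edges in $\{x_1\ge0\}$. By the spectral theorem, \eqref{gap} holds whenever $1$ is an isolated point of the spectrum of the positive transfer matrix of \cite{OS}, whether or not the vacuum is unique.

In Section~\ref{sec:block} we define a local, randomised version of Balaban's block averaging of gauge fields. Iterating it from $V^0=U$ gives gauge fields $V^j$ whose lattice spacing is $\ell_j\to\infty$ in the original units. We regard each $V^j$ as a field on $\Z^d$, and define its rescaled curvature, transported to the origin, by
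\[
F^j_p=g^{-1}\ell_j^{(d-4)/2}\;V^j_{0\to x_p}\,(V^j_p-I)\,(V^j_{0\to x_p})^{-1}.
\]
Here $V_{x\to y}$ is the holonomy along a fixed shortest path.

Let $\kappa$ be a positive definite matrix acting on $\Lambda^2\R^d$. For $q\ne0$ let $C_\kappa(q)$ be the inverse of the compression of $\kappa$ to $q\wedge\R^d$, extended by zero. The \emph{Maxwell field} is the centred Gaussian $\mfg$-valued $2$-form on $\R^d$ with spectral density $C_\kappa\otimes\mathrm{Id}_\mfg$. Let $F^\kappa_p$ be its flux through $p+x$, averaged over $x\in[0,1]^d$.

\begin{theorem}\label{thm}
Let $d\ge5$. There is $\beta_0=\beta_0(d,G)$ such that for every $\beta\ge\beta_0$ there is a positive definite $\kappa$ for which the following holds in every periodic state $\mu$.
\begin{enumerate}
\item[(i)] As $j\to\infty$, the finite dimensional distributions of $F^j$ converge to those of $F^\kappa$. The covariance of $F^\kappa$ lies between $1-Cg^{1/2}$ and $1+Cg^{1/2}$ times that of $F^{\mathrm{Id}}$.
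\item[(ii)] The state $\mu$ has no mass gap. In particular, the spectrum of its transfer matrix accumulates at $1$.
\end{enumerate}
\end{theorem}

There is a mass gap for small $\beta$ \cite{OS}, so the theorem gives a transition from a massive to a massless phase. It also shows that the mass gap conjectured at all couplings for $d=4$ (see \cite{ChaYM}) is false in every higher dimension.

The proof follows the law of $V^j$ exactly through infinitely many steps. The usual obstacle is the large field problem. Regions of large curvature occur with positive density at every scale, and no expansion is valid inside them. The idea that we use against it can be seen in a linear example. Let $\cT$ be an isometry between Euclidean spaces that maps the box $\{|\varphi_\alpha|\le\tau_\alpha\}$ into the cube $\{|\psi_x|\le t\}$. Then
\begin{equation}\label{toy}
\sum_x\big(|(\cT\varphi)_x|-t\big)_+^2\le\sum_\alpha\big(|\varphi_\alpha|-\tau_\alpha\big)_+^2,
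\end{equation}
because the two sides are the squared distances to the cube and to the box. For us, $\cT$ rebuilds the fine curvature from the block curvature and independent Gaussian fluctuations. By \eqref{toy}, a bound that is exactly Gaussian up to height $t$ and only exponential beyond it passes from one scale to the next with no loss in the constant. Since the tail is only exponential, the nonlinear version of \eqref{toy} needs only $\ell^1$ estimates on large curvatures. These follow from the triangle inequality in $G$.

For non-abelian groups, most rigorous information on correlations in infinite volume concerns small $\beta$. This includes the consequences of the master loop equation \cite{Cha,SSZ,CNS} and of the Langevin dynamic \cite{SZZ}. For $U(1)$ in $d\ge4$, the weak coupling phase was established by Guth \cite{Guth} and Fr\"ohlich and Spencer \cite{FS}, using abelian duality. For $SU(2)$ in $d=5$, a transition was observed numerically by Creutz \cite{Creutz} in 1979. Borgs and Seiler \cite{BS} proved non-abelian deconfinement at positive temperature, and Chatterjee \cite{ChaFE} showed that Maxwell theory gives the leading term of the $U(N)$ free energy as $\beta\to\infty$. We know of no earlier proof of either part of Theorem~\ref{thm} for a semisimple group.

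Our method owes most to Balaban. The linear averaging and the block axial gauge come from \cite{B84,B85a}, and the use of gauge invariance to exclude a mass term is central to his work on ultraviolet stability for $d=3,4$ \cite{B85b,B87,B89}. A continuum limit in $d=4$ that builds on this work has recently been announced by OpenAI, as reported in \cite{BCHZ}. In those problems $\beta$ tends to infinity with the number of steps, whereas here it is fixed. For massless spin and gradient models, infrared flows were constructed in \cite{GK,BY,B95,ABKM}. We take the Fourier analysis of block averages from Gaw\c edzki and Kupiainen \cite{GK}, polymer activities with a large field regulator from Brydges and Yau \cite{BY}, and the reassignment of small polymers to single points from \cite{ABKM}. The function that is quadratic near zero and linear beyond is Huber's \cite{Huber}.

We note what is not proved. The threshold $\beta_0$ depends on $N$. We expect that $\kappa$ can be taken scalar, but our averaging is not invariant under permutations of the axes and we do not show this. Part (ii) is proved with block observables, and we do not obtain the expected decay $|x|^{-2d}$ of the correlation of two single plaquettes.

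\section{Preliminaries}\label{sec:pre}

\subsection{Scales}
Sections \ref{sec:pre}--\ref{sec:step} describe one step, at a small coupling $g$. Fix a small $\eta=\eta(d)>0$ and set
\[
T=g^{-\eta},\quad t=g^{-\eta^2},\quad s=g^{-\eta^3},\quad r=g^{-\eta^4},\quad\delta=g^{4/5}.
\]
Let $L$ be the power of $2$ in $[g^{-\eta^5},2g^{-\eta^5})$. The step leads from a fine torus of side $n$ to a coarse torus of side $n'=n/L\ge1/g$, with new coupling
\[
g'=gL^{-(d-4)/2}.
\]
Primed parameters are defined from $g'$. We also use three coarse lengths,
\[
\rho=rL^{-9/10},\qquad\rho_1=rL^{-7/10},\qquad R=rL^{-1/2}.
\]
Constants $c,C$ depend on $d$ and $G$, but exponents of $L,r,s,t,T$ depend only on $d$. We choose $\eta$ small and then $g$ small, so that for all exponents that occur
\[
L^C\ll r,\quad r^C\ll s,\quad s^C\ll t,\quad t^C\ll T,\quad T^C\ll g^{-1/100},\quad t\le t'\le tL^{1/10}.
\]
The symbol $O(g^\infty)$ means $O(g^k)$ for every $k$. Distances are in the maximum norm, and $S^a$ is the $a$-neighbourhood of a set or a site $S$. We fix a smooth $\theta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

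For a vector $u$ and $\tau>0$ let
\[
\Psi_\tau(u)=\tfrac12(|u|-\tau)_+^2,\qquad
\Phi_\tau(u)=\tfrac12|u|^2-\Psi_\tau(u)=\sup_{|v|\le\tau}\big(\la v,u\ra-\tfrac12|v|^2\big).
\]
Thus $\Phi_\tau$ is $\tau$-Lipschitz, $\Phi_\tau(u)\ge\tau|u|-\tau^2/2$, and
\begin{equation}\label{slack}
\Psi_\tau(u)-\Psi_{2\tau}(u)\ge\tfrac14\tau|u|\,\one_{|u|\ge2\tau}.
\end{equation}

\subsection{Kernels}
A field has finitely many matrix valued components attached to each site. A plaquette $p$ is attached to $x_p$. The block of a coarse site $y$ is $B(y)=Ly+\{0,\dots,L-1\}^d$, and we also regard a fine field as a coarse field by attaching to $y$ everything in $B(y)$. We write $|\varphi|_S$ and $|\varphi|_{1,S}$ for the $\ell^2$ and $\ell^1$ norms over the components attached to $S$, and $\sum_S\Psi_\tau(\varphi)$ for the sum over these components.

Kernels are real, defined on $\Z^d$, and translation invariant unless they carry a site index. A coarse kernel is \emph{$a$-smooth} if the derivatives of order $k$ of its symbol are bounded by $C_kL^Ca^{\max(k-1,0)}$ for all $k\ge0$, with $C$ independent of $k$. For $a\ge r/L$ this class is closed under products. It is also closed under inverses, square roots and logarithms of symmetric kernels with spectrum in $[L^{-C},L^C]$. Indeed, when the resolvent is differentiated, each additional differentiated factor costs $L^C$ and saves $a$. By integration by parts, truncating an $a$-smooth kernel at a distance at least $aL^{1/10}$ changes it by $O(g^\infty)$ in every polynomially weighted $\ell^1$ norm.

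We choose the paths $x\to y$ translation covariantly, and so that $y\to x$ is the reverse of $x\to y$. For a kernel $k$ of finite range and a gauge field $V$, put
\[
(k_V\varphi)_\alpha=\sum_{\alpha'}k(\alpha,\alpha')\,V_{x_\alpha\to x_{\alpha'}}\,\varphi_{\alpha'}\,V_{x_\alpha\to x_{\alpha'}}^{-1}.
\]
This is gauge covariant, and $(k^*)_V=(k_V)^*$.

The \emph{axial gauge} on a box with base point $o$ sets $V=I$ on the tree formed by the paths from $o$ that change the coordinates in the order $1,\dots,d$. In this gauge each edge equals the holonomy around a strip of plaquettes that runs along its tree path. So if $|V_p-I|\le\varepsilon$ on a box of side $a$, then $|V_e-I|\le Ca\varepsilon$.

One consequence will be used twice. Let $k$ have range $a\le r$ and entries at most $r^C$, and suppose that $|V_p-I|\le gT^C$ on $S^{10a}$. Then
\begin{equation}\label{locnorm}
\|\one_Sk_V\|\le C\|k\|+gT^C.
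\end{equation}
To see this, cut the torus into boxes with sides between $a$ and $2a$. Only neighbouring boxes are coupled, and for each such pair we compare $k_V$ with $k$ in an axial gauge.

\subsection{The Gaussian step}
For a fine gauge field and a kernel $M$ on fine $2$-forms, set
\[
F_p=(U_p-I)/g,\qquad\psi_p=\big(\tfrac12F_p,\,(M_UF)_p\big),\qquad\Sigma=(\tfrac12,M),\qquad K=\Sigma^*\Sigma=\tfrac14+M^*M.
\]
The pair $\psi_p$ counts as one component. Our effective actions will have main part $\frac12|\psi|^2$. For $M=\frac{\sqrt3}2\mathrm{Id}$ this is the Wilson action. We call $M$ \emph{admissible} if it has range at most $r$, its symbol has $C^{d+2}$ norm at most $L^{1/100}$, and $\frac12\le K\le L^\eta$. Then $\sum_x(1+|x|)|M(x)|\le CL^{1/100}$, so $M$ and $K$ are $r/L$-smooth as coarse kernels.

For a coarse edge $e=(y,y+e_i)$ and a fine edge $b$, let $\mathsf a_e(b)\le L^{1-d}$ be the fraction of the segments $[x,x+Le_i]$, $x\in B(y)$, that contain $b$. The average of a $1$-form $A$ is $\bar A_e=\sum_b\mathsf a_e(b)A_b$. For a $2$-form $F$, let $(PF)_{p'}$ be $L^{(d-4)/2}$ times the mean, over $x\in B(x_{p'})$, of the flux of $F$ through the $L\times L$ square parallel to $p'$ with corner $x$. Then $P\,\dif A=L^{(d-4)/2}\dif\bar A$, and $\|P\|\le1$ by Schur's test.

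\begin{lemma}\label{lem:H}
Let $M$ be admissible. There is a kernel $H$ from coarse to fine $2$-forms such that, with $\bar K=H^*KH$:
\begin{enumerate}
\item[(a)] $PH=1$, $H$ maps closed forms to closed forms, and $H^*KF=0$ if $F$ is closed and $PF=0$;
\item[(b)] $\sup_p\sum_{p'}|H(p,p')|\le L^{-d/2+1/100}$;
\item[(c)] $\inf\mathrm{spec}\,K\le\bar K\le CL^\eta$, and the symbol of $\bar K$ has $C^{d+2}$ norm at most $L^{C\eta}$;
\item[(d)] $H$ and $\bar K$ are $r/L$-smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the unitary representation
\[
F(x)=L^{-d/2}\int_{[-\pi,\pi]^d}\sum_le^{iq_l\cdot x/L}f_l(q)\frac{\dif q}{(2\pi)^d},\qquad q_l=q+2\pi l,\quad l\in(-L/2,L/2]^d\cap\Z^d .
\]
The operator $K$ multiplies $f_l$ by $K^{(l)}=\hat K(q_l/L)$, and $PF$ has Fourier transform $\sum_lu_lf_l$, where
\[
u_l=\mathrm{diag}_{i<i'}\Big(v_iv_{i'}\prod_{k=1}^dv_k\Big)(q_l),\qquad v_k(q)=\frac1L\sum_{a=0}^{L-1}e^{iq_ka/L}.
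\]
Let $\pi_l$ be the projection onto the closed forms at momentum $q_l/L$.

Let $q$ range over $(-3\pi/2,3\pi/2)^d$. There $u_l$ and its derivatives are $O(\prod_k(1+|l_k|)^{-1})$. The matrices $u_0^{-1}$ and $\pi_l$, $l\ne0$, have bounded derivatives of all orders. Put $C_0=(K^{(0)})^{-1}$, and for $l\ne0$ let $C_l$ be the inverse of $\pi_lK^{(l)}\pi_l$ on the range of $\pi_l$. Given a coarse vector $\phi$, set
\[
f_l=C_lu_l^*\lambda,\qquad\lambda=\Big(\sum_lu_lC_lu_l^*\Big)^{-1}\phi .
\]
This minimises $\sum_l\la f_l,K^{(l)}f_l\ra$ subject to $\sum_lu_lf_l=\phi$ and to $f_l=\pi_lf_l$ for $l\ne0$.

For $q\ne0$, each $u_l$ maps closed forms to closed forms, and $u_0$ does so bijectively. Hence $f_0$ is closed if $\phi$ is. If $\tilde f$ is closed and $\sum_lu_l\tilde f_l=0$, then $\sum_l\la K^{(l)}f_l,\tilde f_l\ra=\la\lambda,\sum_lu_l\tilde f_l\ra=0$. So (a) holds for the map $\phi\mapsto f$. These properties survive convex combinations. We define $H$ by averaging over the representatives $q$ of a coarse momentum, with a smooth partition of unity supported in $(-3\pi/2,3\pi/2)^d$.

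Comparison with $f_0=u_0^{-1}\phi$, $f_l=0$ for $l\ne0$, gives $\bar K\le CL^\eta$. The lower bound follows from $PH=1$ and $\|P\|\le1$. The $q$-derivatives of $K^{(l)}$ of orders $1,\dots,d+2$ are at most $1$, and $\sum_lu_lC_lu_l^*\ge cL^{-\eta}$. Therefore $f_l$ has $C^{d+2}$ norm at most $L^{C\eta}\prod_k(1+|l_k|)^{-1}|\phi|$. This gives (c). After integration by parts it also gives
\[
|H(p,p')|\le L^{-d/2+C\eta}(\log L)^d\,(1+|x_p/L-x_{p'}|)^{-d-2},
\]
and hence (b). Finally, (d) holds because the derivatives of $K^{(l)}$ of order $k\ge1$ are at most $C_k(r/L)^{k-1}$.
\end{proof}

\section{Yang--Mills block averages}\label{sec:block}

\subsection{The block kernel}
Suppose that a base point $o_y$ has been chosen in each block. Suppose also that for each coarse edge $e=(y,y+e_i)$ one of the $L^{d-1}$ fine edges crossing from $B(y)$ to $B(y+e_i)$ has been chosen, and call it $b_e$. Put $U$ in the axial gauge in every block. Let $Z_b=U_b$ for an edge inside a block, and $Z_b=U_bU_{b_e}^{-1}$ for a crossing edge, which we attach to $y$. With $\mathbf p$ the orthogonal projection onto $\mfg$, define
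\begin{equation}\label{blockmap}
V_e=\exp\Big(\sum_{b\not\subset B(y+e_i)}\mathsf a_e(b)\,\mathbf p(Z_b-I)\Big)\;U_{b_e}\;\exp\Big(\sum_{b\subset B(y+e_i)}\mathsf a_e(b)\,\mathbf p(Z_b-I)\Big).
\end{equation}
We write $F'_{p'}=(V_{p'}-I)/g'$.

With fixed choices, one defect next to $o_y$ or $b_e$ could spoil the whole average. We therefore let the choices depend on $U$. The \emph{cost} of a base point is $\sum_{b\subset B(y)}|U_b-I|$ in its axial gauge. Given the base points, the cost of $b_e$ is the sum of $|Z_b-I|$ over the crossing edges. The \emph{standard} choices are the lexicographically first ones.

The rule is to take the standard choice if its cost is at most $g^{1/2}$, and the first minimiser of the cost otherwise. To make it smooth, we apply it to $(u_bU_b)$ in place of $U$. The $u_b$ are drawn afresh for each choice, independently, from a smooth conjugation invariant bump function of width $g$ at $I$. This changes costs by at most $gL^C$.

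The probability of each choice is now a smooth gauge invariant function of the edges in one or two blocks. On its support, the cost is within $2g^{1/2}$ of the minimum. The standard choice has probability one if its cost is at most $g^{1/2}/2$. This defines the Markov kernel $U\mapsto V$. The fields $V^j$ of the introduction are obtained by iterating it with the couplings $g_0=g$, $g_{j+1}=g_j'$, and $\ell_j=L_0\cdots L_{j-1}$.

Each $Z_b$ is a holonomy around a loop in two adjacent blocks, so
\begin{equation}\label{Zbound}
|Z_b-I|\le gL^C|F|_{1,y^1}\qquad\text{if $b$ is attached to $y$}.
\end{equation}
For the block curvature we need the correct power of $L$, with no assumption on $U$.

\begin{lemma}\label{lem:l1}
For every $U$, and all choices in the support of their probabilities,
\[
|F'_{p'}|\le CL^{-d/2}\sum_{p\subset\Lambda}|F_p|,
\]
where $\Lambda$ is the union of the four blocks at the corners of $p'$.
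\end{lemma}

\begin{proof}
Let $a=\sum_{p\subset\Lambda}|U_p-I|$. We must show that $|V_{p'}-I|\le CL^{2-d}a$.

Suppose first that $a\le g^{1/2}$. In an axial gauge on $\Lambda$ we have $U=e^A$ with $|A_b|\le CLa$. For any choices, \eqref{blockmap} gives $\log V=\bar A+\dif\lambda+O(L^Ca^2)$, where $\lambda=O(L^Ca)$ is a function on coarse sites. So $V_{p'}-I=(\dif\bar A)_{p'}+O(L^Ca^2)$. Each fine plaquette enters $\dif\bar A$ with weight at most $L^{2-d}$, which proves the bound.

Now let $a>g^{1/2}$. In a box with sides between $L$ and $2L$, an edge lies on the tree path from $o$ to $x$ for at most $CL^{d+1}$ pairs $(o,x)$. By the description of the axial gauge through strips, the mean over $o$ of $\sum_b|U_b-I|$ is at most $CLa$. Hence the four chosen base points have cost at most $CLa$. Also $\Lambda$ carries a gauge transform $\tilde U$ of $U$ with $\sum_{b\subset\Lambda}|\tilde U_b-I|\le CLa$.

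Write the field in the block gauges as $U_{xx'}=h_x\tilde U_{xx'}h_{x'}^{-1}$. The sum of $|h_x-h_{x'}|$ over the edges of a block $B$ is at most $CLa$. By the same count of paths, there is $h_B\in G$ such that the mean of $|h_x-h_B|$ over $B$ is at most $CL^{2-d}a$. Summing along lines gives the same bound for the mean over a face.

For adjacent blocks $B,B'$, the mean of $|U_b-h_Bh_{B'}^{-1}|$ over the crossing edges is therefore at most $CL^{2-d}a$. It follows that the chosen $b_e$ has cost at most $CLa$, and that $|U_{b_e}-h_Bh_{B'}^{-1}|\le CL^{2-d}a$. The exponents in \eqref{blockmap} are at most $L^{1-d}$ times the costs. So $|V_e-h_Bh_{B'}^{-1}|\le CL^{2-d}a$, and we multiply around $p'$.
\end{proof}

\subsection{Coordinates}
For fixed choices, $V$ and the nontrivial $Z_b$ are global coordinates for $U$ in the block gauges. They are Haar distributed if $U$ is, because $U_{b_e}\mapsto V_e$ is a two-sided translation for fixed $Z$. The number of nontrivial $Z_b$ per site does not depend on the choices, and we list them in a fixed order.

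Let $\theta_0(Z)=\theta(|Z-I|/c)$ with $c$ small. The measure $\theta_0\,\dif Z$ is the image of $c_g\varrho(g\zeta)\,\dif\zeta$ under $\zeta\mapsto e^{g\zeta}$. Here $\varrho$ is a smooth invariant function on $\mfg$ of small support, with $0\le\varrho\le\varrho(0)=1$. Thus
\[
\int f\,\dif Z=c_g\int_\mfg\varrho(g\zeta)\Big(f(e^{g\zeta})+\int f\,\dif\varpi\Big)\dif\zeta,\qquad
\dif\varpi=\frac{(1-\theta_0)\,\dif Z}{\int\theta_0\,\dif Z}.
\]
So each $Z_b$ is described by $\zeta_b\in\mfg$ and one more datum: either the instruction $Z_b=e^{g\zeta_b}$, which we call standard, or a value of $Z_b$ away from $I$.

The \emph{label} $\sigma_y$ consists of these data, of $o_y$, and of the edges $b_e$ attached to $y$. Labels carry a measure $\dif\sigma_y$ of total mass at most $e^{CL^d}$, and the standard label is an atom of mass one. Let $m^0_y$ be the product of the factors $\varrho(g\zeta_b)$ and of the probabilities of the choices at $y$. By \eqref{Zbound}, on the support of $m_y^0$,
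\begin{equation}\label{support}
|\zeta|_{1,y}\le L^C|F|_{1,y^1},\qquad\text{and}\qquad|F|_{1,y^1}\ge g^{-1/2}L^{-C}\ \text{ if $\sigma_y$ is not standard}.
\end{equation}

For standard labels, the linearised coordinates of a $1$-form $A$ are $\bar A$ and $\zeta=Y\dif A$. Here the local kernel $Y$ computes the fluxes through the loops that define the $Z_b$. Let $D\zeta=\dif A$ for the form with coordinates $(0,\zeta)$. The kernels $Y,D$ have bounded range and norm at most $L^C$. They satisfy $YD=1$ and $PD=0$, and $F=DYF$ if $F$ is closed and $PF=0$. Hence
\[
\Gamma=(D^*KD)^{-1}
\]
has spectrum in $[L^{-C},L^C]$ and is $r/L$-smooth.

We next make the fluctuations independent, by a change of variables that is valid for every $V$. Let $\vartheta_y$ be the product of $\theta(|F'_{p'}|/4T)$ over the plaquettes attached to $y^{10\rho}$. With $\log\Gamma$ and $YH$ truncated at distance $\rho$, and with $k_0=\lceil\log^2(1/g)\rceil$, put
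\begin{equation}\label{chart}
\Xi=\tfrac12\,\vartheta\,(\log\Gamma)_V\,\vartheta,\qquad W(\Xi)=\sum_{k\le k_0}\frac{\Xi^k}{k!},\qquad\zeta=\mathbf p\,(YH)_VF'+W(\Xi)\,\xi .
\end{equation}
The operator $\Xi$ is symmetric, and $\|\Xi\|\le C\log L$ by \eqref{locnorm}. Therefore $W(\Xi)$ is positive definite, $\|W(\pm\Xi)\|\le L^C$, and $W(-\Xi)W(\Xi)=1+O(g^\infty)$. Since $|e^{-u}W(u)-1|\le\frac12$ for complex $|u|\le k_0/20$, we have
\begin{equation}\label{det}
\log\det W(\Xi)=\Tr\,\Xi+\Theta,\qquad\Theta=\sum_{k>k_0}a_k\Tr\,\Xi^k,\qquad|a_k|\le(20/k_0)^k .
\end{equation}
Here $\Tr\,\Xi=\gamma\sum_y\vartheta_y^2$ with a constant $|\gamma|\le L^C$. We set $m_y=m_y^0\exp(\gamma(\vartheta_y^2-1))$.

Let $\bar M=(\bar K-\frac14)^{1/2}$ and $\bar\Sigma=(\frac12,\bar M)$. By Lemma~\ref{lem:H}(a), the $r/L$-smooth kernel
\[
\cT(\bar\psi,\xi)=\Big(\Sigma H\bar K^{-1}\bar\Sigma^*\bar\psi+\Sigma D\Gamma^{1/2}\xi,\ \ (1-\bar\Sigma\bar K^{-1}\bar\Sigma^*)\bar\psi\Big)
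\]
is an isometry. From now on $\bar M$, $\cT$, $H$ and $D\Gamma^{1/2}$ are truncated at distance $\rho_1$ whenever they carry the subscript $V$. Define
\[
\bar\psi=(\tfrac12F',\bar M_VF'),\qquad\varphi=(\bar\psi,\xi),\qquad\hat\psi=(\psi,0),
\]
and, with $\la\cdot,\cdot\ra_y$ the inner product over the components at $y$,
\[
\omega_y=\tfrac12\la\hat\psi,\hat\psi-\cT_V\varphi\ra_y-\tfrac12\la\varphi,\varphi-\cT_V^*\hat\psi\ra_y .
\]
Then $\sum_y\omega_y=\frac12(|\psi|^2-|\bar\psi|^2-|\xi|^2)$ exactly.

We have shown the following. If $U$ has a gauge invariant density proportional to $e^{-|\psi|^2/2}\mathcal Z(U)$, then $(V,\xi,\sigma)$ has density proportional to
\begin{equation}\label{joint}
e^{-|\bar\psi|^2/2+\Theta}\,\mathcal Z(U)\prod_ym_ye^{-\omega_y}
\end{equation}
with respect to the product of $\dif V$, $\dif\sigma$ and the standard Gaussian law of $\xi$.

The functions $m_y$ and $\omega_y$ depend only on the variables in $y^{R/8}$. They are invariant under coarse gauge transformations, which act on $\xi$ and on the labels by conjugation. The field $U$ on $B(y)$ depends only on the variables within distance $2k_0\rho$ of $y$.

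Call $|\xi_\alpha|$ and $|F'_\alpha|$, for the components $\alpha$ at $y$, the \emph{amplitudes} at $y$. A site is
\begin{itemize}
\item \emph{good} if its label is standard and its amplitudes are at most $2T$;
\item \emph{large} if its label is not standard or some amplitude is at least $T$;
\item \emph{regular} if all sites within distance $R/4$ have standard labels and amplitudes at most $4T$.
\end{itemize}

\begin{lemma}\label{lem:lin}
Let $y$ be regular, and write $V=e^{g'A'}$ in the axial gauge on $y^{R/4}$ with base point $y$. Then on $y^{R/8}$ we have $U=e^{gA}$, where $A\approx A_{\rm lin}$ for a linear function $A_{\rm lin}$ of $(A',\xi)$ with coefficients at most $r^C$. Moreover, on $y^{R/8}$,
\begin{gather*}
F\approx\dif A\approx H\dif A'+D\Gamma^{1/2}\xi\approx H_VF'+(D\Gamma^{1/2})_V\xi,\\
\hat\psi\approx\cT_V\varphi,\qquad\cT_V^*\cT_V\approx1,\qquad\omega\approx0,\qquad\log m\approx0 .
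\end{gather*}
Here $A'$ and $\xi$ are extended by zero outside $y^{R/4}$, and $\approx$ means that each entry of the difference is $O(gT^C)$, together with its first three derivatives in $A'$.
\end{lemma}

\begin{proof}
We have $|A'|\le T^C$, so $F'\approx\dif A'$, and all parallel transports are $\approx I$. Also $\vartheta=1$ on $y^{R/5}$. Truncations and the extension by zero contribute $O(g^\infty)$. So \eqref{chart} gives $\zeta\approx YH\dif A'+\Gamma^{1/2}\xi$.

Taylor's formula in \eqref{blockmap} shows that $A$ is approximated by the form $A_{\rm lin}$ with coordinates $(g'/g)A'$ and $YH\dif A'+\Gamma^{1/2}\xi$. Then $\dif A_{\rm lin}-H\dif A'$ is closed and is annihilated by $P$, so it equals $D\Gamma^{1/2}\xi$. This is the first line.

The first three claims of the second line follow, because $\psi\approx\Sigma\,\dif A$, $\bar\psi\approx\bar\Sigma\,\dif A'$ and $\cT$ is an isometry. Finally, the standard costs are $O(gT^C)$, so $m$ is just a product of factors $\varrho(g\zeta_b)$.
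\end{proof}

\subsection{The energy inequality}
The next lemma is the local and nonlinear form of \eqref{toy}.

\begin{lemma}\label{lem:energy}
Let $\cB\subset S$ be sets of coarse sites, and put $\Omega=S^R$ and $\Omega^+=S^{5R/4}$. Suppose that the sites of $\cB$ are large, that the sites of $S^{2R}\setminus\cB$ are good, and that $(V,\xi,\sigma)$ lies in the support of $\prod_{y\in\Omega}m_y$. Then
\[
\sum_\Omega\Psi_t(\psi)-\sum_{y\in\Omega}\omega_y\le\sum_{\Omega^+}\big(\Psi_s(\xi)+\Psi_{2t'}(\bar\psi)\big)-T|\cB|-|\xi|_{1,\cB}-|F'|_{1,\cB}+gT^C|S| .
\]
\end{lemma}

\begin{proof}
In this proof we write $\cT$ for $\cT_V$, and we omit errors $O(gT^C|S|)$. Let $\Omega_0=\cB^{R/4}$ and $\Omega_1=\cB^{R/2}$. All sites of $\Omega^+\setminus\Omega_0$ are regular.

Put $\tau_\alpha=2s$ for the components of $\xi$ and $\tau_\alpha=4t'$ for those of $\bar\psi$. Write $\varphi=\varphi^\flat+\varphi^\sharp$, where $\varphi^\flat_\alpha$ is the projection of $\varphi_\alpha$ onto the ball of radius $\tau_\alpha$. By Lemma~\ref{lem:H}(b),(c), every fine plaquette $p$ satisfies
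\begin{equation}\label{rows}
\sum_\alpha|\cT(p,\alpha)|\,\tau_\alpha\le4t'L^{-d/2+1/10}+sr^C\le t/10 .
\end{equation}
So the first part $v$ of $\cT\varphi^\flat$ obeys $|v_p|\le t/10$.

We also claim that
\begin{equation}\label{l1phi}
\sum_{\alpha\in\Omega_0}\tau_\alpha|\varphi_\alpha|\le\tfrac1{10}t\,|\psi|_{1,\Omega_1}+|\cB| .
\end{equation}
For the $\bar\psi$ part, Lemma~\ref{lem:l1} gives $|\bar\psi|_{1,\Omega_0}\le L^{-d/2+1/10}|F|_{1,\Omega_1}$. For the $\xi$ part, apply $W(-\Xi)$ to the last equation in \eqref{chart}, and use \eqref{support} and Lemma~\ref{lem:l1}. This gives
\[
|\xi|_{1,\Omega_0}\le r^C|F|_{1,\Omega_1}+O(g^\infty)|\xi|_{1,\Omega_1}.
\]
Since $|\xi|_{1,\Omega_1\setminus\Omega_0}\le T^C|\cB|$ and $|F_p|\le2|\psi_p|$, we obtain \eqref{l1phi}.

Now introduce the operator
\[
\cA=\one_\Omega+\cT^*[\one_\Omega,\cT]=\cT^*\one_\Omega\cT+(1-\cT^*\cT)\one_\Omega .
\]
By definition, $2\sum_\Omega\omega_y=|\psi|^2_\Omega-|\varphi|^2_\Omega-\la\hat\psi,[\one_\Omega,\cT]\varphi\ra$. The commutator involves only sites near the boundary of $\Omega$, where Lemma~\ref{lem:lin} applies. So this expression equals $|\psi|_\Omega^2-\la\varphi,\cA\varphi\ra$. For the same reason $\cA-\cA^*=[1-\cT^*\cT,\one_\Omega]$ is negligible. The left side in the lemma is therefore
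\begin{equation}\label{expand}
-\sum_\Omega\Phi_t(\psi)+\la\varphi^\flat,\cA\varphi\ra-\tfrac12\la\varphi^\flat,\cA\varphi^\flat\ra+\tfrac12\la\varphi^\sharp,\cA\varphi^\sharp\ra .
\end{equation}

Let $\varphi^\partial$ be the restriction of $\varphi^\sharp$ to the sites within $3\rho_1$ of the boundary of $\Omega$. By Lemma~\ref{lem:lin},
\[
\la\varphi^\partial,\cA\varphi^\partial\ra=|\cT\varphi^\partial|^2_\Omega\le|\varphi^\partial|^2 .
\]
As $\cA-\one_\Omega$ involves only those sites, it follows that $\la\varphi^\sharp,\cA\varphi^\sharp\ra\le|\varphi^\sharp|^2_{\Omega^+}$.

Outside $\Omega_0$, Lemma~\ref{lem:lin} lets us replace $\cA\varphi$ by $\cT^*\one_\Omega\hat\psi$ and $\cA\varphi^\flat$ by $\cT^*\one_\Omega\cT\varphi^\flat$. On $\Omega_0$, the operator $\cA$ is the identity. Bounding the contributions of $\Omega_0$ by \eqref{rows} and \eqref{l1phi}, we get
\[
\la\varphi^\flat,\cA\varphi\ra\le\la v,\psi\ra_\Omega+\tfrac15t\,|\psi|_{1,\Omega_1}+|\cB|,\qquad
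\la\varphi^\flat,\cA\varphi^\flat\ra\ge|v|^2_\Omega-t^2r^C|\cB| .
\]
Use $\Phi_t(\psi_p)\ge\la v_p,\psi_p\ra-\frac12|v_p|^2$ outside $\Omega_1$, and $\Phi_t(\psi_p)\ge t|\psi_p|-t^2/2$ on $\Omega_1$. Then \eqref{expand} is at most
\[
\sum_{\Omega^+}\big(\Psi_{2s}(\xi)+\Psi_{4t'}(\bar\psi)\big)-\tfrac12t\,|\psi|_{1,\Omega_1}+t^2r^C|\cB| .
\]

Finally we halve the two thresholds. If the largest amplitude $a$ at $y\in\cB$ is at least $T$, then \eqref{slack} gains $sa/4$ at $y$. This exceeds $t^2r^C+T+|\xi|_{1,y}+|F'|_{1,y}$. Otherwise $\sigma_y$ is not standard. By \eqref{support}, the term $\frac12t|\psi|_{1,\Omega_1}$ then supplies $g^{-1/2}L^{-C}$ for each such $y$, which is again enough.
\end{proof}

\section{The renormalisation step}\label{sec:step}

For a $C^3$ function $f$ of the gauge field, let $f_U(a)=f(e^{ga}U)$, where $a$ is a $\mfg$-valued function on the positively oriented edges. Set
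\[
\|f\|_U=\sum_{k=0}^3\frac1{k!}\sup_{|a_i|_\infty\le1}\big|D^kf_U(0)(a_1,\dots,a_k)\big| .
\]
This seminorm is submultiplicative. On the coarse torus we define $\|\cdot\|_V$ with $g'$ in place of $g$.

\begin{definition}\label{def}
A weight $w\ge0$ is of class $\mathcal C(g)$ if
\[
w(U)=e^{-|\psi|^2/2}\sum_Xz(X,U),
\]
where $M$ is admissible, $X$ runs over all sets of sites, and the following hold.
\begin{enumerate}
\item[(Z1)] The $z(X,\cdot)$ are real, gauge invariant and translation covariant, and depend only on the edges in $X^{r/2}$. Also $z(\emptyset)=1$, and $z(X\cup X')=z(X)z(X')$ if $\mathrm{dist}(X,X')>r$.
\item[(Z2)] $\|z(X)\|_U\le\delta^{|X|}\exp\sum_{X^{r/2}}\Psi_t(\psi)$ for all $U$.
\item[(Z3)] Let $\mathsf z(A)=z(\{x\},e^{gA})$, for $1$-forms in the axial gauge on $x^{r/2}$ with base point $x$. If $|\dif A|_\infty\le t/L$, then $|D^3\mathsf z(A)(a_1,a_2,a_3)|\le g^{9/10}\prod_i|\dif a_i|_\infty$.
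\end{enumerate}
\end{definition}

\begin{proposition}\label{prop}
Let $g$ be small, and let $w$ be of class $\mathcal C(g)$ with $K\ge\frac12+g^{1/2}$. Then the image of $w\,\dif U$ under the block kernel is a positive multiple of $w'\,\dif V$, where $w'$ is of class $\mathcal C(g')$ and $\|K'-\bar K\|\le g^{1/2}$.
\end{proposition}

\begin{proof}
We integrate \eqref{joint}, with $\mathcal Z=\sum_Xz(X)$, over $\xi$ and $\sigma$. In this proof $\E$ is the Gaussian expectation in $\xi$. In Step 1 we choose $M'$, and in Step 2 we expand the integral. In Step 3 we show that the single site terms contract. In Step 4 we regroup the other terms.

\medskip
{\sc Step 1.} Let $\mathcal E_y$ be the event that $|\xi_\alpha|\le2s$ on $y^{3R}$. For $V=e^{g'A'}$ in the axial gauge on $y^{5R}$ with $|\dif A'|_\infty\le5t'$, and for standard labels, put
\[
f(A')=\sum_{x\in B(y)}\E\big[\one_{\mathcal E_y}\,z(\{x\},U)\big].
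\]
This depends only on $A'$ within distance $rL^{-4/5}$ of $y$.

By Lemma~\ref{lem:lin}, the axial coordinates $A^x$ of $U$ around $x$ are linear in $(A',\xi)$ up to $O(gT^C)$ in $C^3$, and $\dif A^x\approx H\dif A'+D\Gamma^{1/2}\xi$. By Lemma~\ref{lem:H}(b), on $\mathcal E_y$ the right side is at most $t/2L$ throughout $y^{R/8}$. So (Z3) applies, and the exponential in (Z2) equals $1$. Thus $f$ has $C^3$ norm at most $\delta T^C$. By the chain rule,
\begin{equation}\label{third}
|D^3f(A')(a_1,a_2,a_3)|\le\Big(L^dg^{9/10}L^{3(-d/2+1/10)}+gT^C\Big)\prod_i|\dif a_i|_\infty\le\tfrac12\,g'^{\,9/10}\prod_i|\dif a_i|_\infty .
\end{equation}

The function $f$ is invariant under constant conjugations. Since $\mfg$ has no nonzero invariant vector, $Df(0)=0$. If $\mfg$ is simple, invariance also makes $D^2f(0)$ a scalar kernel tensored with the inner product of $\mfg$. We write the argument for this case. In general $D^2f(0)$ is a direct sum of such forms over the simple ideals of $\mfg$. One then uses one scalar kernel for each ideal, with the first of them also acting on the orthogonal complement of $\mfg$ among all matrices. These subspaces are orthogonal and invariant under conjugation, so every construction and estimate applies as it stands. We return to this point in Step 3 of Section~\ref{sec:pf}.

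In the axial gauge, $A'$ is a linear function of $\dif A'$. We can therefore write
\[
D^2f(0)(A',A')=\la\dif A',Q_y\dif A'\ra,
\]
where the symmetric kernel $Q_y$ is supported within $rL^{-4/5}$ of $y$ and has entries at most $\delta T^C$. This is where gauge invariance excludes a mass term. The sum $\bar Q=\sum_yQ_y$ is translation invariant.

Let $M'$ be the truncation of $(\bar K-\bar Q-\frac14)^{1/2}$ at distance $\rho_1$. Then $K'=\bar K-\bar Q+O(g^\infty)$, and $\|K'-\bar K\|\le g^{1/2}$. By Lemma~\ref{lem:H}(c), $M'$ is admissible at coupling $g'$; for the upper bound on $K'$, note that $L'/L\to\infty$ as $g\to0$. Let $\psi'=(\frac12F',M'_VF')$.

We distribute the change of action over the sites as follows. With $\bar M$ truncated at $\rho_1$, let
\[
k_y=M'^*\one_yM'-\bar M^*\one_y\bar M+Q_y,\qquad\tilde k_y=k_y-\one_y\sum_{y'}k_{y'} .
\]
Then $\tilde k_y=k_y+O(g^\infty)$ has entries at most $\delta T^C$, and $\sum_y\tilde k_y=0$. Define
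\[
c_y=-f(0)+\tfrac12\big(|\psi'|_y^2-|\bar\psi|_y^2\big)-\tfrac12\la F',(\tilde k_y)_VF'\ra .
\]
It follows that
\begin{equation}\label{counter}
e^{-|\bar\psi|^2/2}=e^{f(0)n'^d}e^{-|\psi'|^2/2}\prod_ye^{c_y},\qquad
c_y\approx-f(0)-\tfrac12D^2f(0)(A',A')\ \text{ at regular }y .
\end{equation}

\medskip
{\sc Step 2.} Let $\chi_y$ be the indicator that $\sigma_y$ is standard, multiplied by $\theta(a/T)$ for every amplitude $a$ at $y$. Let $\tilde\chi_y$ be the product of $\theta(a/2T)$ over all amplitudes in $y^{R/4}$. With all labels set to be standard, define
\[
\lambda_y=\tilde\chi_y\,(\log m_y-\omega_y+c_y),\qquad u_y=\chi_ye^{\lambda_y}-1 .
\]
By Lemma~\ref{lem:lin} and \eqref{counter}, $\|\lambda_y\|_V\le\delta T^C$ for all $(V,\xi)$. Put
\[
\mathcal R(S)=\exp\sum_S\big(\Psi_s(\xi)+\Psi_{2t'}(\psi')\big).
\]
Then $\|u_y\|_V\le\delta T^C\mathcal R(\{y\})$, since $\mathcal R(\{y\})\ge e^T$ when an amplitude at $y$ is at least $T$.

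Insert $1=\sum_\cB\prod_{y\in\cB}(1-\chi_y)\prod_{y\notin\cB}\chi_y$ into \eqref{joint}. Let $\bar X$ be the set of coarse sites whose blocks meet $X$, and collect the terms according to $S=\cB\cup\bar X$. For $y\notin S^R$, the cutoffs ensure that $m_ye^{-\omega_y+c_y}=e^{\lambda_y}$. Hence
\begin{equation}\label{mayer}
\int\dif\sigma\sum_Xz(X,U)\prod_ym_ye^{-\omega_y+c_y}=\sum_SJ(S)\prod_{y\notin S^{2R}}(1+u_y),
\end{equation}
where, with standard labels outside $\cB$,
\[
J(S)=\sum_{\cB\cup\bar X=S}\int\dif\sigma_\cB\;z(X,U)\prod_{y\in\cB}(1-\chi_y)\prod_{y\in S^{2R}\setminus\cB}\chi_y\prod_{y\in S^R}m_ye^{-\omega_y+c_y}\prod_{y\in S^{2R}\setminus S^R}e^{\lambda_y}.
\]
We claim that
\begin{equation}\label{Jbound}
\|J(S)\|_V\le(\delta T^C)^{|S|}\,\mathcal R(S^{2R}).
\end{equation}

On the support of the integrand, the hypotheses of Lemma~\ref{lem:energy} hold. We first add the terms $c_y$ to its conclusion. Since $\sum_y\tilde k_y=0$, the kernel $\sum_{y\in\Omega}\tilde k_y$ is supported near the boundary of $\Omega$. All sites there, and in $S^{2R}\setminus\Omega$, are good. So up to $O(\delta T^C|S|)$,
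\[
\sum_{y\in\Omega}c_y+\sum_{\Omega^+}\Psi_{2t'}(\bar\psi)=\sum_{\Omega^+}\big(\tfrac12|\psi'|^2-\Phi_{2t'}(\bar\psi)\big)\le\sum_{\Omega^+}\Psi_{2t'}(\psi')+2t'|\psi'-\bar\psi|_{1,\Omega^+}.
\]
The last term is at most $\delta T^C(|S|+|F'|_{1,\cB})$. Also $m_y\le1$ outside $\cB^{R/4}$, and $m_y\le e^{L^C}$ everywhere. By (Z2) and Lemma~\ref{lem:energy}, the integrand is therefore bounded in absolute value by
\begin{equation}\label{major}
\delta^{|X|}\exp\big(|S|-\tfrac12T|\cB|-|\xi|_{1,\cB}\big)\,\mathcal R(S^{2R}).
\end{equation}

Now differentiate up to three times in $V$. Each derivative falls on $z(X,U)$, on a cutoff, on a factor $m_y$ or on an exponent, and the bound (Z2) includes the derivatives of $z$. If $\cB=\emptyset$, Lemma~\ref{lem:lin} shows that \eqref{major} is multiplied by at most $T^C|S|^3$. If $\cB\ne\emptyset$, it is multiplied by at most $(g^{-1}|S|(1+|\xi|_{1,\cB}))^C$, because all the local maps involved have derivatives bounded polynomially in $1/g$ and $\xi$. The negative terms in the exponent of \eqref{major} absorb the powers of $g^{-1}(1+|\xi|_{1,\cB})$, and also the mass $e^{CL^d|\cB|}$ of the labels. The sum of $\delta^{|X|}$ over the $X$ with a given $\bar X$ is at most $(2\delta L^d)^{|\bar X|}$. This proves \eqref{Jbound}. It also shows that the terms with $\cB\ne\emptyset$ carry an extra factor $O(g^\infty)$.

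It remains to expand $e^\Theta$. For $ik_0<k\le(i+1)k_0$ with $i\ge1$, write
\[
\Tr\,\Xi^k=\sum_{y_0,\dots,y_i}\Tr\big(\one_{y_0}\Xi^{k_0}\one_{y_1}\cdots\Xi^{k_0}\one_{y_i}\Xi^{k-ik_0}\big).
\]
By \eqref{det}, $\Theta$ is thus a sum of gauge invariant terms $\Theta_{\mathbf y}$, indexed by chains $\mathbf y=(y_0,\dots,y_i)$ with steps of length at most $R$. Each term depends on $V$ within distance $R$ of its chain, and
\[
\|\Theta_{\mathbf y}\|_V\le r^Ce^{-ik_0}\le g^{10(i+1)} .
\]
Expand $\prod_{\mathbf y}(1+(e^{\Theta_{\mathbf y}}-1))$ and collect the terms according to the set $S$ of sites used. This gives $e^\Theta=\sum_SJ_0(S)$ with
\[
\|J_0(S)\|_V\le g^{|S|}\prod_{\mathbf y\subset S}\big(1+2g^{9(i+1)}\big)\le(eg)^{|S|}.
\]

Finally expand the product in \eqref{mayer}, and define
\[
z_1(S,V)=\sum_{\substack{S_0\cup S_1\cup S_2=S\\S_2\cap S_1^{2R}=\emptyset}}J_0(S_0)\,\E\Big[J(S_1)\prod_{y\in S_2}u_y\Big].
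\]
The integral of \eqref{joint} over $\xi$ and $\sigma$ is then $e^{f(0)n'^d}w'$, where
\begin{equation}\label{wprime}
w'=e^{-|\psi'|^2/2}\sum_Sz_1(S,V).
\end{equation}
The terms of $z_1(S)$ depend only on the variables in $S^{3R}$. By independence of the $\xi_\alpha$, the activity $z_1$ factorises over sets at distance more than $10R$. It is gauge invariant and translation covariant. Since $\E e^{\Psi_s(\xi_\alpha)}\le1+e^{-s^2/3}$, we have
\begin{equation}\label{z1}
\|z_1(S)\|_V\le(\delta T^C)^{|S|}\exp\sum_{S^{5R}}\Psi_{2t'}(\psi').
\end{equation}

\medskip
{\sc Step 3.} We improve \eqref{z1} for $S=\{y\}$. Suppose first that $|\psi'|\le2t'$ for all components in $y^{5R}$. Then $|\dif A'|_\infty\le5t'$ in the axial gauge.

By Step 2, the complement of $\mathcal E_y$ and the terms with $\cB\ne\emptyset$ contribute $O(g^\infty)$. The terms with $S_0\ne\emptyset$ contribute $O(g)$, and those with $|X|\ge2$ contribute $O(\delta^2T^C)$. On $\mathcal E_y$ all cutoffs equal one, and $m_{y'}e^{-\omega_{y'}+c_{y'}}=1+O(\delta T^C)$ for $y'\in y^{2R}$. By \eqref{counter},
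\begin{equation}\label{single}
z_1(\{y\},e^{g'A'})=f(A')-f(0)-\tfrac12D^2f(0)(A',A')+O(gT^C)\qquad\text{in }C^3 .
\end{equation}
Taylor's formula and \eqref{third} now give $\|z_1(\{y\})\|_V\le g'^{\,9/10}T^C\le\delta'/10$.

If instead some component in $y^{5R}$ has $|\psi'|>2t'$, we replace $2t'$ by $t'$ in \eqref{z1}. By \eqref{slack} this gains a factor $e^{-t'^2/2}$. In both cases
\begin{equation}\label{z1single}
\|z_1(\{y\})\|_V\le\tfrac1{10}\delta'\exp\sum_{y^{5R}}\Psi_{t'}(\psi').
\end{equation}

\medskip
{\sc Step 4.} Join two sites if their distance is at most $10R$. For a connected set $S$, choose $\pi(S)$ uniformly among the smallest subsets of $S$ with $S\subset\pi(S)^{10R}$. If $|S|\ge2$, then $|\pi(S)|\le|S|/2$, as one sees by two-colouring a spanning tree. For a general $S$, make this choice independently in each component and take the union. Define
\[
z'(X)=\sum_S\mathrm{Prob}(\pi(S)=X)\,z_1(S).
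\]
Then $\sum_Xz'(X)=\sum_Sz_1(S)$, and (Z1) holds because $R\ll r'$.

For connected $S$ with $|S|\ge2$ we have $(\delta T^C)^{|S|}\le(\delta'/10)^{|\pi(S)|}g^{|S|/3}$. Distinct components have disjoint $5R$-neighbourhoods, and each component contains a point of $X$. So \eqref{z1} and \eqref{z1single} give
\[
\|z'(X)\|_V\le\Big(\frac{\delta'}{10}\Big)^{|X|}\Big(1+\sum_{S\ni0\text{ connected}}g^{|S|/3}\Big)^{|X|}\exp\sum_{X^{15R}}\Psi_{t'}(\psi').
\]
At most $(CR^d)^k$ connected sets of size $k$ contain $0$, so (Z2) follows.

On the domain in (Z3) we have $|\psi'|\le t'$ throughout $y^{15R}$. There $z'(\{y\})-z_1(\{y\})=O(\delta^2T^C)$ in $C^3$. In the axial gauge $|a|_\infty\le Cr'|\dif a|_\infty$. Hence (Z3) follows from \eqref{single} and \eqref{third}.
\end{proof}

\section{Proof of the main theorem}\label{sec:pf}

\begin{proof}[Proof of Theorem~\ref{thm}]
The Wilson weight is of class $\mathcal C(g)$, with $K=\mathrm{Id}$ and $z(X)=0$ for $X\ne\emptyset$. Since $d\ge5$, we have $\sum_jg_j^{1/2}\le2g^{1/2}$. By Lemma~\ref{lem:H}(c), each step lowers the bottom of the spectrum of $K$ by at most $g_j^{1/2}$, so Proposition~\ref{prop} can be iterated.

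Thus for every $j$ and all large $n=2^k$, the law of $V^j$ has a density proportional to a weight of class $\mathcal C(g_j)$. Its kernel $K_j$ is given by local formulas, and so does not depend on $n$.

In Step 1 we derive an entropy bound, and in Step 2 we deduce that $F^j$ is nearly Gaussian. In Step 3 we identify the covariance, which proves (i). In Step 4 we prove (ii). In the first two steps we use the notation of Sections~\ref{sec:pre}--\ref{sec:step} for the step from $U=V^j$ to $V=V^{j+1}$, and $o(1)$ tends to zero as $j\to\infty$, uniformly in large $n$.

\medskip
{\sc Step 1.} We first show that
\begin{equation}\label{lower}
\int w'\,\dif V\ge\exp\big(-Cn'^d\log(1/g)\big).
\end{equation}
As $w'\ge0$, we may restrict to the set where all $|V_e-I|\le g'/L$. There $|\psi'_p|\le1$ and $|z'(X)|\le\delta'^{|X|}$.

Put $\mathcal Z(\Lambda)=\sum_{X\subset\Lambda}z'(X)$. For $y\in\Lambda$ we have
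\[
\mathcal Z(\Lambda)=\mathcal Z(\Lambda\setminus y)+\sum_Xz'(X)\,\mathcal Z(\Lambda\setminus X^{r'}),
\]
where the sum is over the sets $y\in X\subset\Lambda$ that are connected by steps of length at most $r'$. We claim, by the usual induction on $|\Lambda|$ (compare \cite{KP}), that $|\mathcal Z(\Lambda)/\mathcal Z(\Lambda\setminus y)-1|\le r'^{-d}$. Indeed, the induction hypothesis gives $0<\mathcal Z(\Lambda\setminus X^{r'})\le C^{|X|}\mathcal Z(\Lambda\setminus y)$, and $\sum_{k\ge1}(Cr'^d\delta')^k\le r'^{-d}$. So $\sum_Xz'(X)\ge2^{-n'^d}$, and \eqref{lower} follows.

Let $\mathbf P$ be the law of $(V,\xi,\sigma)$, and let $\cB$ be the set of sites that are not good. We bound the density \eqref{joint} from above. By (Z2), $\sum_Xz(X)\le(1+\delta)^{n^d}\exp\sum\Psi_t(\psi)$. We apply Lemma~\ref{lem:energy} with $S$ the whole torus, and we normalise with \eqref{wprime} and \eqref{lower}. The normalised density is then at most
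\[
\exp\Big(Cn'^d\log(1/g)+\sum\Psi_s(\xi)-\sum\Phi_{2t'}(\bar\psi)-\tfrac12T|\cB|\Big).
\]

Let $\mathbf Q$ be the product probability measure under which $V$ is Haar distributed, each $\xi_\alpha$ has density proportional to $e^{-\Phi_s}$, and each label has law proportional to $\dif\sigma_y$, weighted by $e^{-T/4}$ if it is not standard. Relative to the reference measure in \eqref{joint}, its normalising constant is at most $2^{n'^d}$. Taking the $\mathbf P$-expectation of the logarithm of the last bound gives
\begin{equation}\label{entropy}
\mathrm{Ent}(\mathbf P|\mathbf Q)+\E_{\mathbf P}\sum\Phi_{2t'}(\bar\psi)+\tfrac14T\,\E_{\mathbf P}|\cB|\le Cn'^d\log(1/g).
\end{equation}

\medskip
{\sc Step 2.} Fix a finite set $\Lambda$ of plaquettes. Let $h$ be a bounded Lipschitz function of $(F_p)_{p\in\Lambda}$ that is invariant under simultaneous conjugation. By gauge invariance, such functions determine the law of $F^j$. By translation invariance, $\E h(F^j)$ equals the average of its translates over all fine sites $x$.

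Let $\mathcal I=\{\alpha:|\xi_\alpha|>s\}$. We use the entropy inequality
\[
\E_{\mathbf P}\phi\le\mathrm{Ent}(\mathbf P|\mathbf Q)+\log\E_{\mathbf Q}e^\phi .
\]
With $\phi=s^2|\mathcal I|/4$ it gives $\E_{\mathbf P}|\mathcal I|\le Cs^{-2}n'^d\log(1/g)$.

Let $\mathcal G$ be the set of fine sites $x$ such that $x$ and $x+\Lambda$ lie in one block $B(y)$, and such that $y^R$ carries no element of $\mathcal I$ and no plaquette with $|F'|>2T$. Since $R^d\log(1/g)\ll s$, the bound \eqref{entropy} shows that, apart from an expected fraction $o(1)$, all sites $x$ lie in $\mathcal G$ and in the block of a regular site.

At these sites the transports inside the block are $\approx I$, and $F\approx H_VF'+(D\Gamma^{1/2})_V\xi$ by Lemma~\ref{lem:lin}. By \eqref{entropy} and translation invariance, $\E_{\mathbf P}|F'_{p'}|\le C\log(1/g)$. Hence $\E_{\mathbf P}|(H_VF')_p|=o(1)$ by Lemma~\ref{lem:H}(b). Therefore
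\[
\E h(F^j)=n^{-d}\,\E_{\mathbf P}\mathcal H+o(1),\qquad\mathcal H=\sum_{x\in\mathcal G}h\Big(\big((D\Gamma^{1/2})_V\xi\big)_{x+\Lambda}\Big).
\]

Under $\mathbf Q$, given $V$ and $\mathcal I$, the variables $\xi_\alpha$ with $\alpha\notin\mathcal I$ are independent standard Gaussians conditioned to lie in a ball. Since $K\ge\frac12$, we have $\|D\Gamma^{1/2}\|\le\sqrt2$. So by \eqref{locnorm}, $\mathcal H$ is a Lipschitz function of these variables with constant $C_hn^{d/2}$.

Let $\bar{\mathcal H}=\E_{\mathbf Q}[\mathcal H\,|\,V,\mathcal I]$. Gaussian concentration remains valid after conditioning on a convex set \cite{Ledoux}, so $\log\E_{\mathbf Q}e^{a(\mathcal H-\bar{\mathcal H})}\le C_ha^2n^d$ for all real $a$. The entropy inequality and \eqref{entropy}, optimised over $a$, yield
\[
n^{-d}\,\big|\E_{\mathbf P}(\mathcal H-\bar{\mathcal H})\big|\le C_h\big(L^{-d}\log(1/g)\big)^{1/2}=o(1).
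\]
Up to $o(1)$, each term of $\bar{\mathcal H}$ is the expectation of $h$ for the Gaussian field with covariance $D\Gamma D^*$, restricted to $x+\Lambda$.

Let $C_K$ be the inverse of the compression of $K$ to the closed $2$-forms in $\ell^2$, extended by zero. By Lemma~\ref{lem:H}(a), the closed forms are the $K$-orthogonal sum of the range of $D$ and the image under $H$ of the closed coarse forms. Hence
\begin{equation}\label{split}
C_K=D\Gamma D^*+HC_{\bar K}H^*,\qquad PC_KP^*=C_{\bar K}.
\end{equation}
The entries of $HC_{\bar K}H^*$ are $o(1)$ by Lemma~\ref{lem:H}(b). We conclude that $\E h(F^j)$ differs by $o(1)$ from the expectation of $h$ for the centred Gaussian field with covariance $C_{K_j}$.

After averaging over the choices in the block kernels, $h(F^j)$ is a continuous local function of the original gauge field. So the conclusion holds in every periodic state.

\medskip
{\sc Step 3.} Let $P_{ij}$ be the operator $P$ with block side $\ell_j/\ell_i$. It is the composition of the operators $P$ of the intermediate steps. By \eqref{split} and the bound on $K'-\bar K$,
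\begin{equation}\label{compare}
(1-Cg_i^{1/2})\,P_{ij}C_{K_i}P_{ij}^*\le C_{K_j}\le(1+Cg_i^{1/2})\,P_{ij}C_{K_i}P_{ij}^*\qquad(i<j).
\end{equation}
In the notation of Lemma~\ref{lem:H}, the symbol of $P_{ij}C_{K_i}P_{ij}^*$ is $\sum_lu_l\hat C_{K_i}(q_l\ell_i/\ell_j)u_l^*$. For $q\ne0$, dominated convergence shows that it tends to $\mathsf C^{\kappa_i}(q)$ as $j\to\infty$. Here $\kappa_i=\hat K_i(0)$ and
\[
\mathsf C^\kappa(q)=\sum_{l\in\Z^d}u_l^\infty\,C_\kappa(q_l)\,(u_l^\infty)^*,
\]
where $u_l^\infty$ is defined with $v_k(q)=\int_0^1e^{iq_kx}\dif x$. This is the spectral density of $F^\kappa$, and
\begin{equation}\label{zero}
\mathsf C^\kappa(q)-C_\kappa(q)\to0\qquad\text{as }q\to0 .
\end{equation}

By \eqref{compare}, $\mathsf C^{\kappa_i}\ge\frac12\mathsf C^{\mathrm{Id}}$. Letting $q\to0$ along the axes bounds the diagonal entries of $\kappa_i$. Since $\kappa_i\ge\frac12$, a subsequence of $(\kappa_i)$ converges to a positive definite $\kappa$. Letting $j\to\infty$ and then $i\to\infty$ in \eqref{compare}, we see that the symbols of $C_{K_j}$ converge boundedly to $\mathsf C^\kappa$. With Step 2, this proves the convergence in (i). The comparison with $F^{\mathrm{Id}}$ is the case $i=0$ of \eqref{compare}.

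If $\mfg$ is not simple, this argument gives one matrix $\kappa$ for each simple ideal. Part (i) is then understood in this sense: each ideal has its own effective coupling, and the spectral density is the direct sum of the corresponding $C_\kappa\otimes\mathrm{Id}$.

\medskip
{\sc Step 4.} Suppose that $\mu$ satisfies \eqref{gap}. By symmetry it does so in every direction. Let $h(F)=e^{-|F|^2}$. Averaged over the choices, $h(F^j_p)$ is a gauge invariant function of the original edges in $\ell_j(x_p+[0,2]^d)$, bounded by $1$. Given the original field, the choices made in disjoint regions are independent.

Let $\tilde p$ be a plaquette with $(x_{\tilde p})_i\ge(x_p)_i+3$ for some $i$. By \eqref{gap}, for every $a\ge0$,
\[
\big|\E\,h(F^j_p)h(F^j_{\tilde p})-\E\,h(F^j_p)h(F^j_{\tilde p+ae_i})\big|\le Ce^{-m\ell_j}.
\]
Let $j\to\infty$ using (i), and then let $a\to\infty$ using the Riemann--Lebesgue lemma. We find that $h(F_p^\kappa)$ and $h(F^\kappa_{\tilde p})$ are uncorrelated.

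For two centred jointly Gaussian real variables $X,\tilde X$ with fixed variances, $\E e^{-X^2-\tilde X^2}$ is strictly increasing in the square of their covariance. Hence $F^\kappa_p$ and $F^\kappa_{\tilde p}$ are uncorrelated. The covariance of $F^\kappa$ thus has finite range, and $\mathsf C^\kappa$ extends continuously to $q=0$.

By \eqref{zero}, the function $C_\kappa$, which is homogeneous of degree zero, would then be constant. This is impossible, because the range of $C_\kappa(q)$ is $q\wedge\R^d$, which depends on the direction of $q$. This proves (ii).
\end{proof}

\end{document}
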